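\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CPbar}{\overline{\mathbb{C}P}{}^2}
\newcommand{\Int}{\operatorname{int}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Knotted surfaces that cannot be made rationally convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every positive genus we find infinitely many smooth isotopy classes of closed oriented surfaces in $\C^2$ that have no rationally convex representative. The rational hull of any surface in these classes has dimension at least three. Likewise, every closed non-orientable surface that has a Lagrangian embedding in $\C^2$ has infinitely many totally real knot types with no Lagrangian representative. The obstruction applies to arbitrary compact sets, and comes from gauge theory on the finite coverings of the complement. On the other hand, every oriented knot type becomes realisable after adding sufficiently many trivial handles.
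\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

The subject of this paper is how a rationally convex surface can be knotted in $\C^2$. The \textbf{rational hull} $r(K)$ of a compact set $K\subset\C^2$ consists of the points $z$ such that every complex algebraic curve through $z$ meets $K$, and $K$ is \textbf{rationally convex} if $r(K)=K$. By Duval--Sibony \cite{DS}, a closed totally real surface is rationally convex exactly when it is Lagrangian for some K\"ahler form on $\C^2$. Asking which knot types have rationally convex representatives thus extends the problem of Lagrangian knots to surfaces with complex tangencies. All surfaces and isotopies below are smooth.

For the weaker notion of holomorphic convexity, the knot type plays no role. By Forstneri\v{c} \cite{For} and Slapar \cite{Sla}, every closed oriented surface of genus $g\ge1$ in $\C^2$ is isotopic to one whose complex tangencies are $2g-2$ hyperbolic points, and which has a basis of tubular Stein neighbourhoods. In $\C^n$ with $n\ge3$ rational convexity is just as flexible: using Lagrangian caps \cite{EM}, Cieliebak--Eliashberg \cite{CE} showed that every compact strictly pseudoconvex domain is isotopic to a rationally convex one. In $\C^2$ there are exceptions, found by Nemirovski--Siegel \cite{NS} and Mark--Tosun \cite{MT}, which are ruled out by the diffeomorphism type of the domain. Restrictions on the knot type are known for tori. Luttinger \cite{Lut} gave the first ones, and Dimitroglou Rizell--Goodman--Ivrii \cite{DGI} proved that all Lagrangian tori are unknotted.

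For surfaces of negative Euler characteristic, the evidence has pointed towards flexibility. Building on \cite{Lin} and \cite{DR}, Dimitroglou Rizell--Lawrence \cite{DL} constructed rationally convex surfaces of every genus $g\ge2$ with only hyperbolic complex tangencies. They showed that the number of knot types obtained tends to infinity with $g$, and they also produced knotted non-orientable Lagrangians. This raises the question of whether \emph{every} knot type of genus $g\ge2$, or at least of large genus, can be realised. In Section \ref{sec:proofs} we show that the answer is negative in each genus.

\begin{thm}\label{thm:oriented}
For every $g\ge1$ there are infinitely many isotopy classes of closed connected oriented surfaces of genus $g$ in $\C^2$ that contain no rationally convex surface. More precisely, every surface $\Sigma$ in one of these classes has the following properties:
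\begin{enumerate}
\item $r(\Sigma)$ has topological dimension at least three in every neighbourhood of every point of $\Sigma$; and
\item no closed tubular neighbourhood of $\Sigma$ is rationally convex.
\end{enumerate}
\end{thm}

Nothing is assumed here about the complex tangencies, which may be degenerate or non-isolated. The trivial disc bundle over a surface of genus $g\ge1$ does have rationally convex embeddings \cite{NS}, so Part (2) is a property of the knot type alone.

The same method restricts honest Lagrangians. A closed non-orientable surface has a Lagrangian embedding in $\C^2$ if and only if its Euler characteristic is $-4m$ with $m\ge1$; see \cite{Giv,She}. In each of these cases we obtain an analogue of Luttinger's theorem.

\begin{thm}\label{thm:nonorientable}
For every $m\ge1$ there are infinitely many pairwise non-isotopic closed connected non-orientable totally real surfaces in $\C^2$ of Euler characteristic $-4m$, none of which is isotopic to a Lagrangian surface. Properties (1) and (2) of Theorem \ref{thm:oriented} hold throughout their isotopy classes.
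\end{thm}

To our knowledge, these are the first restrictions on the knot type of a rationally convex or Lagrangian surface of negative Euler characteristic in $\C^2$, apart from those on the normal Euler number. Both follow from an obstruction for arbitrary compact sets, proved in Section \ref{sec:obstruction}. It involves a class of closed oriented four-manifolds that we call \textbf{admissible}; see Definition \ref{dfn:admissible}. This class contains all $\Z/2$-homology spheres and all symplectic manifolds with $b_1=0$ and $b^+\equiv3 \pmod 4$. We write $S^4=\C^2\cup\{\infty\}$.

\begin{thm}\label{thm:obstruction}
Let $K\subset\C^2$ be compact, and let $p\colon\tilde U\to S^4\setminus K$ be a covering of finite degree. Give $\tilde U$ the pulled back smooth structure and orientation. If $\tilde U$ has a smooth orientation-preserving embedding into an admissible four-manifold, then $p$ is trivial over $S^4\setminus r(K)$. In particular, if $p$ is non-trivial then $K$ is not rationally convex.
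\end{thm}

\begin{ex}
The double cover of $S^4$ branched along a two-sphere is a $\Z/2$-homology sphere. Hence no smooth two-sphere in $\C^2$ is rationally convex, as also follows from Nemirovski's work \cite{Nem}. For the Clifford torus, which is rationally convex, the double branched cover is the non-admissible manifold $S^2\times S^2$.
\end{ex}

To prove Theorem \ref{thm:obstruction} we lift the algebraic curves that avoid $K$ to the covering, and complete the lifts inside a K3 surface. The result is a complex curve, so it satisfies the adjunction formula. If the monodromy is non-trivial, a surgery lowers its genus without changing its self-intersection number, and this violates the adjunction inequality. The use of adjunction inequalities in the study of hulls goes back to Nemirovski \cite{Nem}. Genus bounds from the Bauer--Furuta invariants of connected sums were developed in \cite{MMP,IMT}. The principle that ambient first homology carried by a surface improves the adjunction inequality is due to Ozsv\'ath--Szab\'o \cite{OS}.

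The second ingredient, in Section \ref{sec:construction}, is a connected surface of each positive genus in the standard $S^4$ with an irregular branched cover that is symplectic and admissible. The construction uses half of the pattern of Luttinger surgeries that Fintushel--Park--Stern \cite{FPS} performed on a product of two genus-two surfaces. It was suggested by Martelli's observation \cite{Mar} that the double cover of $S^4$ branched along Ivan\v{s}i\'c's link of five tori is covered by a product of surfaces.

Finally, in Section \ref{sec:stable} we extend the construction of \cite{DL} to show that all obstructions disappear after stabilisation.

\begin{thm}\label{thm:stable}
Let $\Sigma\subset\C^2$ be any closed connected oriented surface. For all sufficiently large $n$, the connected sum of $\Sigma$ with the unknotted surface of genus $n$ is isotopic to a rationally convex surface with only hyperbolic complex tangencies.
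\end{thm}

\section{Coverings of the complement and the rational hull}\label{sec:obstruction}

\subsection{Admissible four-manifolds}

\begin{dfn}\label{dfn:admissible}
A closed connected oriented four-manifold is \textbf{admissible} if it is a connected sum $M'\#Q\#k\CPbar$, where $k\ge0$, $Q$ is a $\Z/2$-homology sphere, and $M'$ is either $S^4$ or a symplectic manifold that satisfies
\begin{enumerate}
\item[(a)] $b^+(M')>1$ and $b^+(M')-b_1(M')\equiv3\pmod4$; and
\item[(b)] $\langle c_1(M')\cup\xi\cup\eta,[M']\rangle\equiv0\pmod 4$ for all $\xi,\eta\in H^1(M';\Z)$.
\end{enumerate}
\end{dfn}

Gauge theory enters only through the following combination of known results.

\begin{prp}\label{prp:adjunction}
Let $M$ be admissible and let $X$ be a K3 surface. Every closed connected oriented surface $G\subset M\#X$ of genus $g(G)\ge1$ with $G\cdot G\ge0$ satisfies $G\cdot G\le 2g(G)-2$.
\end{prp}

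\begin{proof}
The canonical spin$^c$ structure of a closed symplectic four-manifold with $b^+>1$ has Seiberg--Witten invariant $\pm1$ \cite{Tau}. Ishida--Sasahira \cite[Theorem A]{IS} proved the following: if two closed almost complex four-manifolds satisfy (a) and (b), and their canonical spin$^c$ structures have odd Seiberg--Witten invariants, then their connected sum has a non-zero Bauer--Furuta invariant. Since $X$ satisfies (a) and (b), the manifold $M'\#X$ has a non-zero Bauer--Furuta invariant. For $M'=S^4$ the same holds because this invariant refines the Seiberg--Witten invariant \cite{BF}.

The Bauer--Furuta invariant of a connected sum is the smash product of the invariants of the summands. It is the identity for $Q$ with its spin structure, and for $\CPbar$ with $c_1$ a generator \cite{Bau}. Put $n=G\cdot G$. It follows that $M\#X\#n\CPbar$ has non-zero invariants for spin$^c$ structures with
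$$c_1=c\pm E_1\pm\dots\pm E_n,$$
where $c\in H^2(M\#X)$ is fixed, the $E_i$ are the exceptional classes, and the signs are arbitrary. The corresponding Seiberg--Witten equations then have solutions for every metric.

Blowing up $n$ points of $G$ gives a surface $G'$ of the same genus with $G'\cdot G'=0$. The neck-stretching argument of Kronheimer--Mrowka \cite{KM} yields $|\langle c_1,[G']\rangle|\le2g(G)-2$; see also \cite[Section 4.2]{IS}. For a suitable choice of signs, the left-hand side is at least $n$.
\end{proof}

\subsection{Algebraic curves have trivial monodromy}

Let $K$ and $p$ be as in Theorem \ref{thm:obstruction}. Denote the degree of $p$ by $d$, and regard $\tilde U$ as an open subset of an admissible manifold $M$. Pulling $p$ back by the map $\CP^2\to S^4$ that collapses the line at infinity $\ell_\infty$, we get a covering $\hat p$ of $\CP^2\setminus K$.

\begin{prp}\label{prp:curves}
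The covering $\hat p$ is trivial over every smooth projective curve $C\subset\CP^2\setminus K$.
\end{prp}

\begin{proof}
Suppose that it is non-trivial over $C$. Then $d\ge2$ and $C$ has positive genus. Choose a closed round ball $B\subset\C^2$ containing $K$ in its interior. We take it so large that $C$ is transverse to $\partial B$ and $C\setminus\Int B$ is a disjoint union of closed discs. Then $C\cap B$ is connected and $\pi_1(C\cap B)\to\pi_1(C)$ is onto, so $p$ is non-trivial over $C\cap B$.

\emph{Step 1: An arc in a K3 surface.} Let $X$ be a projective K3 surface. A projective embedding of high degree, followed by a generic linear projection, gives a finite holomorphic map $f\colon X\to\CP^2$ of degree at least $d$. Its branch locus $A$ is a non-empty curve, since $\CP^2$ is simply connected. The projective transformations that move $A$ off $B$ form a non-empty open set. After composing $f$ with a generic one of these, we have $A\cap B=\emptyset$ and $f$ is transverse to $C$. In particular $f^{-1}(C)$ is a smooth curve, and $f^{-1}(B)$ consists of at least $d$ disjoint copies of $B$.

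By B\'ezout's theorem, $A$ meets one of the discs $\Delta$ of $C\setminus\Int B$. A point of $A\cap\Delta$ has fewer than $\deg f$ preimages, so some component $\tilde\Delta$ of $f^{-1}(\Delta)$ is ramified over $\Delta$. Fix $z\in\partial\Delta$, and choose a properly embedded arc $\gamma'\subset\tilde\Delta$ joining two different preimages of $z$. Select components $B_1,\dots,B_d$ of $f^{-1}(B)$ so that $\gamma'$ runs from $\partial B_1$ to $\partial B_2$.

\emph{Step 2: An arc in the covering.} The set $p^{-1}(S^4\setminus\Int B)$ consists of $d$ disjoint closed balls $B_1',\dots,B_d'\subset M$. Since $p$ is non-trivial over the connected surface $C\cap B$, there is a properly embedded arc $\gamma''\subset p^{-1}(C\cap B)$ joining two different preimages of $z$. We number the balls so that $\gamma''$ runs from $\partial B_1'$ to $\partial B_2'$.

\emph{Step 3: A complex curve.} Form the closed oriented manifold
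$$Z=\Big(X\setminus\bigcup_{i=1}^d\Int B_i\Big)\cup\Big(M\setminus\bigcup_{i=1}^d\Int B_i'\Big),$$
where $\partial B_i$ is glued to $\partial B_i'$ by identifying both with $\partial B$, using collars pulled back from $\C^2$. The open subset
$$V=\Big(X\setminus\bigcup_{i=1}^d\Int B_i\Big)\cup p^{-1}(B\setminus K)\subset Z$$
is a complex surface, and $f$ and $p$ combine to a holomorphic map $\pi\colon V\to\CP^2$. The canonical bundles of both pieces of $V$ are trivial, and the pieces meet along three-spheres. Hence $c_1(V)=0$ by the Mayer--Vietoris sequence.

Since $C$ avoids $K$, the preimage $\pi^{-1}(C)$ is a compact smooth complex curve. Let $G_0$ be its component that contains the circle $\gamma=\gamma'\cup\gamma''$. It contains $\tilde\Delta$, so it is a ramified cover of a curve of positive genus. The Riemann--Hurwitz and adjunction formulas give
\begin{equation}\label{eq:G0}
g(G_0)\ge2\qquad\text{and}\qquad G_0\cdot G_0=2g(G_0)-2 .
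\end{equation}

\emph{Step 4: Surgery.} The circle $\gamma$ meets the sphere $\partial B_1$ transversely in exactly one point. In particular it does not separate $G_0$. Choose a neighbourhood $S^1\times D^1\times D^2$ of $\gamma$ in $Z$ that meets $G_0$ in $S^1\times D^1\times\{0\}$. Replace it by $D^2\times\partial(D^1\times D^2)$, and replace the annulus in $G_0$ by the two discs $D^2\times\partial D^1\times\{0\}$. This produces a manifold $Z'$ and a connected oriented surface $G\subset Z'$ of genus $g(G_0)-1$. Take a normal vector field of $G_0$ which along the annulus is a non-zero constant vector of the last factor $D^2$. It extends without zeros over the two discs, so $G\cdot G=G_0\cdot G_0$.

A regular neighbourhood of $\partial B_1\cup\gamma$ is a punctured $S^1\times S^3$, and surgery on $S^1\times\{\mathrm{pt}\}$ with either framing turns it into a ball. Thus $Z'$ is also the result of cutting $Z$ along $\partial B_1$ and capping off with two balls. In other words,
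$$Z'\cong M\#X\#(d-2)(S^1\times S^3).$$
The last $d-2$ summands are removed by surgeries along circles, which generically miss $G$. By \eqref{eq:G0}, we end up with a surface $G\subset M\#X$ satisfying $g(G)\ge1$ and $G\cdot G=2g(G)$. This contradicts Proposition \ref{prp:adjunction}.
\end{proof}

\subsection{Trivialising the covering off the hull (Proof of Theorem \ref{thm:obstruction})}

First we note that $\hat p$ is trivial over every projective curve $C_0\subset\CP^2\setminus K$, even a singular or reducible one. Such a curve is connected. Write $C_0=\{P=0\}$ with $P$ reduced, and let $C=\{P+\epsilon P'=0\}$, where $P'$ is generic of the same degree and $\epsilon\neq0$ is small. Then $C$ is smooth, and it lies in a neighbourhood of $C_0$ that avoids $K$ and deformation retracts onto $C_0$. The Milnor fibre of a reduced plane curve singularity is connected, so $\pi_1(C)\to\pi_1(C_0)$ is onto. The claim now follows from Proposition \ref{prp:curves}.

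The $d$ points of $p^{-1}(\infty)$ give sections $s_1,\dots,s_d$ of $\hat p$ over $\ell_\infty$. Given $z\in\C^2\setminus r(K)$, choose a projective curve $C_z$ through $z$ that avoids $K$. The sections extend uniquely over $C_z\cup\ell_\infty$, and this enumerates the fibre over $z$ as $s_1(z),\dots,s_d(z)$. A second curve $C_z'$ gives the same enumeration, since $\hat p$ is trivial over $C_z\cup C_z'\cup\ell_\infty$.

For small $v\in\C^2$, the translate $C_z+v$ still avoids $K$, and translations fix $\ell_\infty$ pointwise. By homotopy lifting, $s_i(z+v)$ therefore depends continuously on $v$. Continuity at $\infty$ holds because each point outside a ball containing $K$ lies on a complex line that misses the ball. Hence the $s_i$ trivialise $p$ over $S^4\setminus r(K)$. \qed

\begin{cor}\label{cor:branched}
Let $\Sigma_0\subset\C^2$ be a closed surface which is the branch set of an orientation-preserving branched covering $M\to S^4$, where $M$ is admissible. Then every surface $\Sigma$ isotopic to $\Sigma_0$ has Properties (1) and (2) of Theorem \ref{thm:oriented}.
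\end{cor}

\begin{proof}
By isotopy extension, $\Sigma$ is also the branch set of such a covering $p\colon M\to S^4$. Its restriction to the complement of a closed tubular neighbourhood of $\Sigma$ is non-trivial, so Theorem \ref{thm:obstruction} gives (2).

For (1), let $O$ be a small open ball centred at a point of $\Sigma$. Some component $\tilde O$ of $p^{-1}(O\setminus\Sigma)$ has degree at least two. Suppose that $\dim(r(\Sigma)\cap O)\le2$. The complement of a closed set of dimension at most two in a connected four-manifold is non-empty and connected \cite[Chapter IV]{HW}. Hence $\tilde O\setminus p^{-1}(r(\Sigma))$ is a connected covering of $O\setminus r(\Sigma)$ of degree at least two. This contradicts Theorem \ref{thm:obstruction}.
\end{proof}

\section{Surfaces with symplectic branched covers}\label{sec:construction}

A branched covering is \textbf{simple} if the monodromy around each meridian of the branch set is a transposition. This section is devoted to the following result.

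\begin{thm}\label{thm:covers}
There are closed connected surfaces in $S^4$ of each of the following types that are branch sets of simple orientation-preserving coverings $M\to S^4$, with $M$ symplectic and admissible:
\begin{enumerate}
\item orientable of genus $m+1$, for any $m\ge0$;
\item non-orientable of Euler characteristic $-2m$ and normal Euler number zero, for any $m\ge1$.
\end{enumerate}
\end{thm}

We first present $S^4$ as the result of four torus surgeries on a manifold $N$. We then find a branched cover of $N$ which is a surface bundle, and in which these surgeries lift to Luttinger surgeries. Corners are rounded without further mention.

\subsection{A surgery description of the four-sphere}

Let $F$ be the compact oriented surface of genus one with one boundary component. We build it from a disc $F_0$ and two one-handles with cocores $\alpha_1,\alpha_2$. Let $a_1,a_2\subset\Int F$ be simple closed curves that meet transversely in one point, where $a_i$ runs once over the $i$-th handle and avoids the other.

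Let $H$ be the three-dimensional handle-body of genus two. We build it from a ball $H_0$ and two one-handles with cocores $\Delta_1,\Delta_2$, and put $c_j=\partial\Delta_j$. Let $b_1,b_2\subset\partial H$ be disjoint simple closed curves, where $b_j$ runs once over the $j$-th handle and avoids the other. Denote by $b_{1j}$ and $b_{2j}$ the two boundary curves of a thin annulus around $b_j$. We orient $c_j$ so that it \emph{enters this annulus through $b_{jj}$}.

The closed oriented four-manifold
$$N=\partial(F\times H)=(F\times\partial H)\cup(\partial F\times H)$$
contains the four disjoint tori
$$T_{ij}=a_i\times b_{ij}\subset F\times\partial H,\qquad i,j\in\{1,2\}.$$
On them we consider the curves
$$\lambda_{ii}=a_i\times\{\mathrm{pt}\},\qquad\lambda_{ij}=\{\mathrm{pt}\}\times b_{ij}\quad(i\ne j).$$
Use the product framing to push $\lambda_{ij}$ to the boundary of a tubular neighbourhood of $T_{ij}$, and let $\mu_{ij}$ be a meridian, with either orientation. By \textbf{the surgery on $T_{ij}$} we mean removing this neighbourhood and regluing it so that $\mu_{ij}+\lambda_{ij}$ bounds a disc.

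\begin{lma}\label{lma:sphere}
The four surgeries turn $N$ into a manifold diffeomorphic to $S^4$.
\end{lma}

\begin{proof}
The product handle decomposition of $F\times H$ has one zero-handle, four one-handles, and four two-handles $e_{kl}$. The belt sphere of $e_{kl}$ is $\partial(\alpha_k\times\Delta_l)$. Thus $T_{ij}$ meets the belt sphere of $e_{ij}$ transversely in one point, and it misses the other three. We choose the points in the definition of the $\lambda_{ij}$ away from the one-handles of $H$ and $F$. The four curves $\lambda_{ij}$ then avoid the two-handles. Each of them runs once over a single one-handle, a different one for each curve.

The surgery on $T_{ij}$ is the product of a circle with an integral Dehn surgery along $\lambda_{ij}$. It is therefore the effect on the boundary of attaching a round handle $S^1\times D^2\times D^2$ to $F\times H$. Dividing $S^1$ into two intervals splits the round handle into a two-handle $e'_{ij}$, attached along $\lambda_{ij}$, and a three-handle $e''_{ij}$. The attaching sphere of $e_{ij}''$ is obtained from $T_{ij}$ by replacing an annulus around $\lambda_{ij}$ with two parallel copies of the core of $e'_{ij}$.

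Consequently the handles $e''_{ij}$ cancel the handles $e_{ij}$, after which the handles $e'_{ij}$ cancel the four one-handles. The surgered manifold is thus the boundary of a five-ball.
\end{proof}

\subsection{A branched covering of the handle-body}

Fix $m\ge0$. Let $d_+\in\{2,3\}$ have the same parity as $m$, and put
$$d_-=d_++m,\qquad d=d_++d_-.$$
Note that $d_-$ is even and that $d\ge4$. Let $R^0_\pm\to\partial H$ be the cyclic covering defined by
$$H_1(\partial H)\to\Z/d_\pm,\qquad b_j\mapsto0,\quad c_j\mapsto1.$$
Choose a disc $D\subset\partial H$ disjoint from the one-handles and from the two thin annuli, and identify it with $\{|z|\le2\}\subset\C$.

We define two coverings $q_\pm\colon R_\pm\to\partial H$. The first is just $R_-=R_-^0$. To obtain $R_+$, replace two of the sheets of $R_+^0$ over $D$ by the branched double cover
$$\{(z,w)\in D\times\C;\ w^2=z^{2m}-1\},$$
which is trivial over $\partial D$. For $m=0$ we instead put $R_+=R_+^0$. Since
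$$\chi(R_+)=-2d_+-2m=-2d_-=\chi(R_-),$$
both $R_+$ and $R_-$ are diffeomorphic to the same closed connected surface $S$. We orient them by pulling back the orientation of $\partial H$.

\begin{lma}\label{lma:handlebody}
The map $q_+\sqcup q_-$ extends to a simple branched covering $q\colon Y\to H$, where $Y\cong S\times[0,1]$ and $\partial Y=R_+\sqcup R_-$. Its branch set $\tau$ can be taken to consist of $m$ arcs if $m\ge1$, and of one circle if $m=0$.
\end{lma}

\begin{proof}
The preimage $c_j^\pm=q_\pm^{-1}(c_j)$ is a single circle. The surface $R_\pm\setminus(c_1^\pm\cup c_2^\pm)$ is connected, since it covers a connected surface and a curve parallel to $c_1$ has connected preimage. By the classification of surfaces there is an orientation-reversing diffeomorphism $R_-\to R_+$ that takes $c_j^-$ to $c_j^+$ and respects the co-orientations pulled back from $\partial H$. We use it to identify $R_+\sqcup R_-$ with the oriented boundary of $Y=S\times[0,1]$. Then $c_j^+\cup c_j^-$ bounds a vertical annulus $A_j$, whose oriented boundary circles cover $c_j$ with degrees $d_+$ and $d_-$.

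A permutation with two cycles, of lengths $d_+$ and $d_-$, is a product of $d$ transpositions that generate a transitive group: use $d_\pm-1$ of them for each cycle, and twice a transposition that joins the cycles. The associated simple branched cover of a disc is connected, has two boundary circles, and has Euler characteristic zero. Hence $\partial A_j\to c_j$ extends to a simple branched covering $A_j\to\Delta_j$. Taking the product with an interval defines $q$ over the one-handles of $H$.

The remaining part $Y_0\subset Y$ is the product of an interval and a connected surface with boundary, so it is a handle-body. We have defined a simple branched covering $\partial Y_0\to\partial H_0=S^2$ of degree $d$. Berstein--Edmonds \cite[Section 6]{BE} proved that, for a compact connected orientable three-manifold with connected boundary, any simple branched covering of $S^2$ of degree at least three by the boundary extends to a simple branched covering of the three-ball. This defines $q$ over $H_0$.

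It remains to reduce the number of components of $\tau$, which we do by Montesinos' move; see \cite{Pie}. The monodromy group of $Y_0\to H_0$ is transitive and generated by transpositions. So the monodromy group of $q$ is the full symmetric group. Suppose that $\tau$ has a closed component and at least one other component. Join them by an embedded arc with interior in $\Int H\setminus\tau$. Changing the arc by a loop conjugates the monodromy at one end by an arbitrary permutation. We may thus assume that the two meridians, based along the arc, have monodromies $(1\,2)$ and $(2\,3)$.

A ball around the arc meets $\tau$ in two parallel strands, and its preimage is a disjoint union of balls. Insert three half twists between the strands. The cube of the half twist fixes the pair $((1\,2),(2\,3))$, so the covering over the boundary sphere is unchanged, and the preimage of the ball is again a union of balls. The total space is therefore unchanged relative to its boundary, as is the monodromy group, while the two components have been merged. Repeating this proves the lemma.
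\end{proof}

For $m\ge1$, the boundary of $\tau$ is $\{z^{2m}=1\}\subset D$. Any permutation of these points is induced by a diffeomorphism of $D$ supported in the interior, and such a diffeomorphism lifts to the double cover. After changing the coordinate on $D$, we may therefore assume that
\begin{equation}\label{eq:arcs}
\text{each arc of $\tau$ joins a root of $z^m=1$ to a root of $z^m=-1$.}
\end{equation}

\subsection{The surfaces and their covers}

Choose a smooth map $\phi\colon F\to S^1\subset\C$ which is surjective on fundamental groups and equal to $1$ near $\partial F$. For $\nu\in\{1,2\}$ define
$$\Phi=\{(x,z)\in F\times D;\ z^{2m}=\phi(x)^\nu\},\qquad \Sigma_{m,\nu}=\Phi\cup(\partial F\times\tau)\subset N,$$
with the convention that $\Phi=\emptyset$ if $m=0$. The closed surface $\Sigma_{m,\nu}$ is disjoint from the tori $T_{ij}$. By Lemma \ref{lma:sphere} we can thus regard it as a surface in $S^4$.

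\begin{lma}\label{lma:type}
The surface $\Sigma_{m,2}$ is connected and orientable of genus $m+1$. For $m\ge1$, the surface $\Sigma_{m,1}$ is connected and non-orientable, with Euler characteristic $-2m$ and normal Euler number zero.
\end{lma}

\begin{proof}
For $m=0$ the surface is the torus $\partial F\times\tau$. For $m\ge1$ it is the union of $m$ annuli and the unbranched $2m$-fold cover $\Phi$ of $F$, so its Euler characteristic is $-2m$.

If $\nu=2$, then $\Phi$ has the two components $\{z^m=\pm\phi\}$, and by \eqref{eq:arcs} each annulus joins one to the other. Orient one component as a cover of $F$, and the other one oppositely. This orientation extends over the annuli.

If $\nu=1$, then $\Phi$ is connected. Each annulus joins two boundary circles that are both oriented as $\partial F$, so the orientation of $\Phi$ does not extend. A non-zero constant vector field on $D$ gives a nowhere vanishing normal field of $\Phi$. Since $\tau$ consists of arcs, this field extends without zeros over $\partial F\times\tau$.
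\end{proof}

Next we construct the cover. Let $E\to F\times\partial H$ be obtained from $F\times R_+^0$ by replacing the two chosen sheets over $F\times D$ with
$$\{(x,z,w)\in F\times D\times\C;\ w^2=z^{2m}-\phi(x)^\nu\}.$$
This makes sense because, near $F\times\partial D$, the latter set splits into the two sheets $w=\pm z^m\sqrt{1-\phi^\nu z^{-2m}}$. For $m=0$ we put $E=F\times R_+^0$. In either case $\partial E=\partial F\times R_+$, and
$$M_0=E\cup(\partial F\times Y)\cup(F\times R_-)\longrightarrow N$$
is a simple covering of degree $d$ with branch set $\Sigma_{m,\nu}$. We orient $M_0$ by pulling back the orientation of $N$.

Since $Y\cong S\times[0,1]$, the manifold $M_0$ is an $S$-bundle over the closed surface of genus two
$$\hat F=F\cup(\partial F\times[0,1])\cup F.$$
Let $\hat\phi\colon\hat F\to S^1$ be equal to $\phi$ on the first copy of $F$, and to $1$ elsewhere. By construction, the bundle is the pull-back under $\hat\phi$ of a mapping torus $S_\psi\to S^1$. Its monodromy $\psi$ is a diffeomorphism of $S=R_+$ supported in $q_+^{-1}(D)$.

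By Moser's argument we may take $\psi$ to preserve an area form. This area form induces a closed two-form on $S_\psi$, whose pull-back $\omega_S$ to $M_0$ is non-degenerate on the fibres and satisfies $\omega_S^2=0$. Hence
$$\omega=\omega_S+\omega_{\hat F}$$
is symplectic for any area form $\omega_{\hat F}$ on the base. We choose the sign of $\omega_{\hat F}$ so that $\omega$ induces the given orientation. Put $R'_\pm=q_\pm^{-1}(\partial H\setminus D)$. On the two subsets $F\times R'_\pm\subset M_0$, the form $\omega$ is a sum of area forms on the factors.

The covering is trivial near each $T_{ij}$. The lifts of this torus are the tori $a_i\times\tilde b\subset F\times R'_\pm$, where $\tilde b$ is a lift of $b_{ij}$. They are Lagrangian, as are their parallel copies, so their product framings are their Lagrangian framings. The surgeries on the $T_{ij}$ therefore lift to $4d$ Luttinger surgeries on $M_0$. By \cite{Lut,ADK}, the resulting manifold $M$ has a symplectic form that agrees with $\omega$ on the complement $M^\circ$ of small open tubular neighbourhoods of the tori. Altogether, we have obtained a simple orientation-preserving covering
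$$M\to S^4$$
with branch set $\Sigma_{m,\nu}$, where $M$ is connected and symplectic.

\begin{ex}
The genus-two surface $\Sigma_{1,2}$ has a seven-fold branched cover that is obtained by $28$ Luttinger surgeries on a bundle with fibre of genus five and base of genus two.
\end{ex}

\subsection{Admissibility of the cover (Proof of Theorem \ref{thm:covers})}

In view of Lemma \ref{lma:type}, it remains to check that $M$ satisfies (a) and (b) of Definition \ref{dfn:admissible}.

\emph{Condition (a).} The tangent bundle of $M_0$ is the sum of a vertical and a horizontal plane bundle, with Euler classes $e_v$ and $e_h$. These classes are pulled back from the three-manifold $S_\psi$ and the surface $\hat F$, respectively. So $p_1(M_0)=e_v^2+e_h^2=0$. Torus surgeries preserve the signature and the Euler characteristic, which gives $\sigma(M)=0$ and $\chi(M)=\chi(\hat F)\chi(S)=4d_-$. Therefore
$$b^+(M)-b_1(M)=\tfrac12(\chi(M)+\sigma(M))-1=2d_--1.$$
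Since $d_-$ is even and positive, this proves (a).

For Condition (b) we need to control the first cohomology.

\begin{lma}\label{lma:H1}
Let $\xi\in H^1(M;\Q)$. Then $\xi|_{M^\circ}$ extends to a class $\xi_0\in H^1(M_0;\Q)$. This class vanishes on all loops $a_i\times\{\mathrm{pt}\}$ and $\{\mathrm{pt}\}\times\tilde b$ in $F\times R'_\pm$, where $\tilde b$ is a lift of $b_1$ or $b_2$.
\end{lma}

\begin{proof}
Regard $\xi$ as a class on the complement of the lifted tori in $M_0$. For each such torus, the lifts $\tilde\mu$ and $\tilde\lambda$ of $\mu_{ij}$ and $\lambda_{ij}$ satisfy
\begin{equation}\label{eq:relation}
\xi(\tilde\mu)+\xi(\tilde\lambda)=0 .
\end{equation}
Fix one of the signs $\pm$. Removing the two thin annuli from $\partial H\setminus D$ leaves a connected planar surface. Its preimage in $R'_\pm$ consists of copies $P_v$, indexed by $v\in\Z/d_\pm$. Crossing a lift of the $j$-th annulus in the direction of $c_j$ leads from $P_v$ to $P_{v+1}$.

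Let $a_i'$ be a parallel copy of $a_i$, and put $u_i(y)=\xi(a_i'\times\{y\})$ for $y\in R'_\pm$. The function $u_1$ is defined and locally constant away from the lifts of $b_{21}$ and $b_{22}$. When $y$ crosses such a lift $\tilde b$, the loop $a_1'\times\{y\}$ passes once through the torus $a_2\times\tilde b$. So $u_1$ jumps by $\pm\xi(\tilde\mu)$, where $\tilde\mu$ is the meridian of that torus. The same holds for $u_2$ and the lifts of $b_{11}$ and $b_{12}$.

Going from $P_v$ to $P_{v+1}$ along a lift of $c_1$, we first cross a lift of $b_{11}$. This is the only place on the way where $u_2$ jumps, and there \eqref{eq:relation} reads $\xi(\tilde\mu)=-u_1(P_v)$. Arguing in the same way with $c_2$, we get
$$\begin{pmatrix}u_1(P_{v+1})\\u_2(P_{v+1})\end{pmatrix}=\begin{pmatrix}1&\epsilon\\\epsilon'&1\end{pmatrix}\begin{pmatrix}u_1(P_v)\\u_2(P_v)\end{pmatrix}.$$
The signs $\epsilon,\epsilon'\in\{\pm1\}$ do not depend on $v$, since all the data are lifted from $N$. The eigenvalues of the matrix are either $0,2$ or $1\pm\sqrt{-1}$, and none of these is a root of unity. As the sequence is periodic in $v$, both $u_1$ and $u_2$ vanish on every $P_v$.

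Each $u_i$ has just one possible jump across each lifted annulus, so all jumps are zero. Thus $\xi$ vanishes on every meridian $\tilde\mu$, which means that it extends to $M_0$. The extension vanishes on $a_i\times\{\mathrm{pt}\}$ because $u_i=0$. It vanishes on the lifts of $b_1$ and $b_2$ by \eqref{eq:relation}, applied to the lifts of $T_{21}$ and $T_{12}$.
\end{proof}

\emph{Condition (b).} Let $\xi,\eta\in H^1(M;\Q)$. By Lemma \ref{lma:H1} they vanish on $\partial M^\circ$, and hence on the reglued copies of $T^2\times D^2$. So they come from classes in $H^1(M^\circ,\partial M^\circ;\Q)$, whose extensions by zero to $M_0$ are $\xi_0$ and $\eta_0$. The first Chern classes of $M$ and $M_0$ agree on $M^\circ$. Consequently
$$\langle c_1(M)\cup\xi\cup\eta,[M]\rangle=\langle e_h\cup\xi_0\cup\eta_0,[M_0]\rangle+\langle e_v\cup\xi_0\cup\eta_0,[M_0]\rangle .$$

The first term is a multiple of the value of $\xi_0\cup\eta_0$ on the fibre $R_-$. The lifts of $b_1$ and $b_2$ are disjoint curves that cut $R_-$ into planar pieces, so they span a Lagrangian subspace of $H_1(R_-;\Q)$. Both classes vanish on this subspace, and hence their cup product on $R_-$ is zero.

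For the second term, consider the section $\hat F\times\{y\}$ given by a point $y\in R'_+$. It identifies the map $\pi_1(M_0)\to\pi_1(S_\psi)$ with the surjection
$$\pi_1(S)\rtimes\pi_1(\hat F)\to\pi_1(S)\rtimes\Z,$$
whose kernel is contained in $\pi_1(\hat F)$. The group $H_1(\hat F)$ is generated by the curves $a_i$ in the two copies of $F$, so $\xi_0$ and $\eta_0$ vanish on the section by Lemma \ref{lma:H1}. They are therefore pulled back from $S_\psi$, as is $e_v$. Since $S_\psi$ is three-dimensional, the second term is zero too. This proves (b), and with it Theorem \ref{thm:covers}. \qed

\section{Knot types without rationally convex representatives}\label{sec:proofs}

We use the following observation on connected sums. Let $M\to S^4$ be a simple covering branched along $\Sigma$. Over a small ball around a point of $\Sigma$, it consists of one branched double cover and a number of trivial sheets. Let $\Sigma'\subset S^4$ be another closed connected surface, with double branched cover $M'$. Forming the connected sum inside the small ball, we see that $\Sigma\#\Sigma'$ is the branch set of a simple covering $M\#M'\to S^4$.

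\begin{proof}[Proof of Theorem \ref{thm:oriented}]
Let $\Sigma$ be the surface of genus $g$ from Theorem \ref{thm:covers}, placed away from $\infty$, and let $M$ be its admissible cover. Let $\kappa\subset S^4$ be the spun trefoil. The double cover $Q$ branched along this two-sphere is a $\Z/2$-homology sphere with $H_1(Q)=\Z/3$. For each $n\ge0$, the connected sum $\Sigma\#n\kappa$ has genus $g$ and has the admissible branched cover $M\#nQ$. Corollary \ref{cor:branched} gives Properties (1) and (2) for its entire isotopy class.

These classes are pairwise different. Indeed, the first homology of the double cover branched along $\Sigma\#n\kappa$ is the sum of $(\Z/3)^n$ and a finitely generated group that does not depend on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonorientable}]
Let $\Pi\subset S^4$ be the standard projective plane with normal Euler number $+2$. Its double branched cover is $\CPbar$; recall that the double cover branched along a surface with normal Euler number $e$ has signature $-e/2$. Let $M$ be the admissible cover of $\Sigma_{m,1}$. The surface
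$$\Sigma_{m,1}\,\#\,2m\Pi\,\#\,n\kappa$$
has the admissible branched cover $M\#2m\CPbar\#nQ$. By Lemma \ref{lma:type}, its Euler characteristic is $\chi=-4m$ and its normal Euler number is $e=4m$.

A closed connected non-orientable surface in $\C^2$ with $\chi+e=0$ is isotopic to a totally real one, by the Eliashberg--Kharlamov cancellation theorem; see \cite{For}. Corollary \ref{cor:branched} shows that no surface in this isotopy class is rationally convex. By \cite{DS}, none of them is Lagrangian. Different values of $n$ are distinguished as in the previous proof.
\end{proof}

\section{Adding trivial handles (Proof of Theorem \ref{thm:stable})}\label{sec:stable}

A \textbf{cap} of a Legendrian link is a compact Lagrangian surface in the symplectisation with this link as its concave boundary, and with no other boundary. We take two facts from \cite{DL}. Neither was used in the previous sections.

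\begin{itemize}
\item[(A)] Let $L$ be an oriented exact cap of a split union of once-stabilised Legendrian unknots in $S^3$. Then the union of $L$ and a trivial system of discs in $D^4$ is isotopic to a rationally convex surface with only hyperbolic complex tangencies. This is the construction in the proof of \cite[Theorem 5.1 and Corollary 5.2]{DL}, where the only property of the cap that is used is its exactness.
\item[(B)] For each $k\ge1$, the Legendrian unknot in the standard $\R^3$ with $\mathtt{rot}=0$ and $\mathtt{tb}=-2k-1$ has an oriented exact cap of genus $k+1$, whose union with a trivial disc is unknotted. This is built from Lin's cap \cite{Lin}; see \cite[Theorem 5.1 and Proposition 6.1]{DL}.
\end{itemize}

Put $\Sigma$ in the normal form of \cite{KSS}. It then consists of a trivial system of discs bounded by an unlink $\Lambda_0\subset S^3$, a collection of oriented band moves that turn $\Lambda_0$ into an unlink $\Lambda_1$, and a trivial system of discs bounded by $\Lambda_1$. The link with its bands determines $\Sigma$ up to isotopy.

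Shrink each band into a small Darboux ball, and arrange it there as the standard Legendrian surgery between two facing cusps. Approximate the rest of $\Lambda_0$ by Legendrian arcs. Both links are now Legendrian. They agree outside the small balls, so a stabilisation performed there stabilises both of them. We can therefore arrange that each component of $\Lambda_0$ is stabilised, and that the $i$-th component of $\Lambda_1$ has $\mathtt{rot}=0$ and $\mathtt{tb}=-2k_i-1$ with $k_i\ge1$.

The components of an unlink lie in disjoint open balls, each of which is contactomorphic to the standard $\R^3$ \cite{Eli}. Legendrian unknots there are classified by $\mathtt{tb}$ and $\mathtt{rot}$ \cite{EF}. Hence each component of $\Lambda_0$ is, inside its own ball, a cusp-connected sum of split once-stabilised unknots. Likewise, each component of $\Lambda_1$ has a cap as in (B) in the symplectisation of its own ball.

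Legendrian isotopies and surgeries give exact Lagrangian cobordisms that can be concatenated \cite{EHK}. Concatenate the cusp-connected sums, the surgeries from $\Lambda_0$ to $\Lambda_1$, and the caps. Each cap has connected boundary, so the result $L$ is exact, and (A) applies to it.

Below $\Lambda_0$, the resulting closed surface is a trivial system of discs. Above $\Lambda_1$, it is a trivial system of discs with $k_i+1$ trivial handles added to the $i$-th disc. So it is the connected sum of $\Sigma$ with the unknotted surface of genus $n=\sum_i(k_i+1)$. One more stabilisation of each sign on a component of $\Lambda_1$ raises $n$ by one, so all large $n$ occur. \qed

\begin{rmk}
A single trivial handle already creates an $S^2\times S^2$ summand in every branched cover. By Proposition \ref{prp:adjunction} such a cover is not admissible, so Corollary \ref{cor:branched} no longer applies. We do not know whether the number of handles in Theorem \ref{thm:stable} can be bounded independently of $\Sigma$.
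\end{rmk}

\begin{thebibliography}{MMP}

\bibitem[ADK]{ADK} D. Auroux, S. K. Donaldson and L. Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003), 185--203.

\bibitem[Bau]{Bau} S. Bauer, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants II}, Invent. Math. 155 (2004), 21--40.

\bibitem[BE]{BE} I. Berstein and A. L. Edmonds, \emph{On the construction of branched coverings of low-dimensional manifolds}, Trans. Amer. Math. Soc. 247 (1979), 87--124.

\bibitem[BF]{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants I}, Invent. Math. 155 (2004), 1--19.

\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, \emph{The topology of rationally and polynomially convex domains}, Invent. Math. 199 (2015), 215--238.

\bibitem[DGI]{DGI} G. Dimitroglou Rizell, E. Goodman and A. Ivrii, \emph{Lagrangian isotopy of tori in $S^2\times S^2$ and $\CP^2$}, Geom. Funct. Anal. 26 (2016), 1297--1358.

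\bibitem[DL]{DL} G. Dimitroglou Rizell and M. G. Lawrence, \emph{Rationally convex surfaces with hyperbolic complex tangencies}, arXiv:2502.03357.

\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Lagrangian approximation of totally real concordances}, arXiv:2408.16614.

\bibitem[DS]{DS} J. Duval and N. Sibony, \emph{Polynomial convexity, rational convexity, and currents}, Duke Math. J. 79 (1995), 487--513.

\bibitem[EF]{EF} Y. Eliashberg and M. Fraser, \emph{Topologically trivial Legendrian knots}, J. Symplectic Geom. 7 (2009), 77--127.

\bibitem[EHK]{EHK} T. Ekholm, K. Honda and T. K\'alm\'an, \emph{Legendrian knots and exact Lagrangian cobordisms}, J. Eur. Math. Soc. 18 (2016), 2627--2689.

\bibitem[Eli]{Eli} Y. Eliashberg, \emph{Classification of contact structures on $\R^3$}, Internat. Math. Res. Notices (1993), 87--91.

\bibitem[EM]{EM} Y. Eliashberg and E. Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. 23 (2013), 1483--1514.

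\bibitem[For]{For} F. Forstneri\v{c}, \emph{Complex tangents of real surfaces in complex surfaces}, Duke Math. J. 67 (1992), 353--376.

\bibitem[FPS]{FPS} R. Fintushel, B. D. Park and R. J. Stern, \emph{Reverse engineering small 4-manifolds}, Algebr. Geom. Topol. 7 (2007), 2103--2116.

\bibitem[Giv]{Giv} A. B. Givental, \emph{Lagrangian imbeddings of surfaces and the open Whitney umbrella}, Funct. Anal. Appl. 20 (1986), 197--203.

\bibitem[HW]{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

\bibitem[IMT]{IMT} N. Iida, A. Mukherjee and M. Taniguchi, \emph{An adjunction inequality for the Bauer--Furuta type invariants, with applications to sliceness and 4-manifold topology}, arXiv:2102.02076.

\bibitem[IS]{IS} M. Ishida and H. Sasahira, \emph{Stable cohomotopy Seiberg--Witten invariants of connected sums of four-manifolds with positive first Betti number}, arXiv:0804.3452.

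\bibitem[KM]{KM} P. B. Kronheimer and T. S. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994), 797--808.

\bibitem[KSS]{KSS} A. Kawauchi, T. Shibuya and S. Suzuki, \emph{Descriptions on surfaces in four-space I. Normal forms}, Math. Sem. Notes Kobe Univ. 10 (1982), 75--125.

\bibitem[Lin]{Lin} F. Lin, \emph{Exact Lagrangian caps of Legendrian knots}, J. Symplectic Geom. 14 (2016), 269--295.

\bibitem[Lut]{Lut} K. M. Luttinger, \emph{Lagrangian tori in $\R^4$}, J. Differential Geom. 42 (1995), 220--228.

\bibitem[Mar]{Mar} B. Martelli, \emph{Five tori in $S^4$}, arXiv:2401.03460.

\bibitem[MMP]{MMP} C. Manolescu, M. Marengon and L. Piccirillo, \emph{Relative genus bounds in indefinite four-manifolds}, arXiv:2012.12270.

\bibitem[MT]{MT} T. E. Mark and B. Tosun, \emph{On contact type hypersurfaces in 4-space}, Invent. Math. 228 (2022), 493--534.

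\bibitem[Nem]{Nem} S. Nemirovski, \emph{Complex analysis and differential topology on complex surfaces}, Russian Math. Surveys 54 (1999), 729--752.

\bibitem[NS]{NS} S. Nemirovski and K. Siegel, \emph{Rationally convex domains and singular Lagrangian surfaces in $\C^2$}, Invent. Math. 203 (2016), 333--358.

\bibitem[OS]{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Higher type adjunction inequalities in Seiberg--Witten theory}, J. Differential Geom. 55 (2000), 385--440.

\bibitem[Pie]{Pie} R. Piergallini, \emph{Covering moves}, Trans. Amer. Math. Soc. 325 (1991), 903--920.

\bibitem[She]{She} V. V. Shevchishin, \emph{Lagrangian embeddings of the Klein bottle and the combinatorial properties of mapping class groups}, Izv. Math. 73 (2009), 797--859.

\bibitem[Sla]{Sla} M. Slapar, \emph{On Stein neighborhood basis of real surfaces}, Math. Z. 247 (2004), 863--879.

\bibitem[Tau]{Tau} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

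\end{thebibliography}

\end{document}
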